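\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Euc}{\mathrm{Euc}}
\newcommand{\Tame}{\mathrm{Tame}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\Tie}{\mathrm{Tie}}
\newcommand{\Trap}{\mathrm{Trap}}
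\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\sL}{\mathsf{L}}

\begin{document}
\title{Geodesic stars of every order in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of a $\gamma$-Liouville quantum gravity ($\gamma$-LQG) surface is a $k$-star if it is the common endpoint of $k$ otherwise disjoint geodesics. For every $k$, we compute the Hausdorff dimension of the set of $k$-stars to first order as $\gamma\to0$. It equals
\[
d_\gamma-\Big(\frac{k^3-k}{24}+o(1)\Big)(d_\gamma-2),
\]
where $d_\gamma$ is the dimension of the surface. In particular, stars of any given order exist for small $\gamma$ and their dimension tends to $2$, as conjectured in \cite{BK25}. The formula comes from a scaling limit: in logarithmic polar coordinates, the geodesics to a fixed point converge to coalescing Brownian motions on the circle. We also show that for small $\gamma$ there are pairs of points joined by four disjoint geodesics. This happens neither in the Brownian sphere nor in the directed landscape.
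\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Geodesics in planar random geometry tend to merge, and the points where they fail to do so carry much of the structure of the space. Call $z$ a \emph{$k$-star} if there are $k$ non-trivial geodesics from $z$, its \emph{arms}, any two of which meet only at $z$. Write $\fS_k$ for the set of $k$-stars. Stars play a central role in Miermont's proof of the convergence of quadrangulations \cite{Mie13}, and they govern the ways in which two points can be joined by several geodesics \cite{MQ20,Gwy21,Dau23}. In $\gamma$-Liouville quantum gravity ($\gamma$-LQG), a fixed point is a.s.\ not a $2$-star \cite{GM20}. So $\fS_k$ is an exceptional set for $k\ge2$, and the basic question is to find its dimension.

The answer is known in two exactly solvable models. In the Brownian sphere, which corresponds to $\gamma=\sqrt{8/3}$, the dimension is $5-k$ for $k\le4$ and there are no $6$-stars \cite{MQ20,LG22}. In the directed landscape the dimensions are $5,4,2$ for $k=1,2,3$, and there are no $4$-stars \cite{Dau23}. Both computations use explicit laws which are not available for general $\gamma$.

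For general $\gamma$, Dauvergne \cite{Dau23} predicted that $\fS_3$ has dimension $2$. Bhatia, Gwynne and Harper \cite{BGH26} proved the corresponding lower bound, along with lower bounds for $\fS_2$. Bhatia and Kavvadias \cite{BK25} established strong confluence of geodesics for all $\gamma\in(0,2)$, and explained how it implies that $\fS_k$ is empty once $k$ exceeds a constant depending on $\gamma$. They conjectured \cite[Section 6.1]{BK25} that for each fixed $k$, the dimension of $\fS_k$ is deterministic and tends to $2$ as $\gamma\to0$. To our knowledge, $5$-stars had not been shown to exist for any $\gamma$. We prove this conjecture and find the first correction term for all $k$.

\begin{theorem}[informal]
For small $\gamma$, the set of $k$-stars has codimension approximately $\frac{k^3-k}{24}(d_\gamma-2)$, where $d_\gamma$ is the dimension of $\gamma$-LQG.
\end{theorem}

\subsection{The $\gamma$-LQG metric and the main results}

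Let $h$ be a whole plane Gaussian free field (GFF), let $\gamma\in(0,2)$, and put $\xi=\gamma/d_\gamma$. The $\gamma$-LQG metric $D_h$ is obtained by weighting Euclidean length by $e^{\xi h}$, after mollification and renormalisation \cite{DDDF20,GM21}. Its properties are recalled in Section \ref{sec:prelim}. We write $\dim_{D_h}$ and $\dim_{\Euc}$ for Hausdorff dimension with respect to $D_h$ and to the Euclidean metric.

\begin{theorem}[formal]\label{thm:main}
For all $k\ge1$ and $\gamma\in(0,2)$, both $\dim_{D_h}\fS_k$ and $\dim_{\Euc}\fS_k$ are a.s.\ constant. Let $\lambda_k=(k^3-k)/24$. For each fixed $k$, as $\gamma\to0$,
\[
\dim_{D_h}\fS_k=d_\gamma-(\lambda_k+o(1))(d_\gamma-2),\qquad
\dim_{\Euc}\fS_k=2-(\lambda_k+o(1))(d_\gamma-2).
\]
In particular, $\fS_k$ is a.s.\ non-empty for small $\gamma$, and both dimensions tend to $2$.
\end{theorem}

\begin{remark}
Since $\lambda_3=1$, we get $\dim_{D_h}\fS_3=2+o(d_\gamma-2)$. This agrees with Dauvergne's prediction, although the proof does not use the topological reasoning behind it. The theorem is asymptotic: it does not give the dimensions at a fixed $\gamma$, and it neither requires nor determines the value of $d_\gamma$.
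\end{remark}

The number $\lambda_k$ is the exponential rate at which $k$ Brownian motions on a circle collide. It enters through our second result. For $\alpha\in\RR$ and $t\ge0$, follow the argument continuously, starting from $\alpha$, along the geodesic from $e^{i\alpha}$ to $0$. Let $\Theta_t(\alpha)$ be its value when the geodesic first reaches modulus $e^{-t}$.

\begin{theorem}\label{thm:flow}
Fix $\alpha_1,\dots,\alpha_m\in\RR$. As $\gamma\to0$, the processes $(\Theta_{s/(d_\gamma-2)}(\alpha_j))_{s\ge0}$ converge jointly in law, locally uniformly in $s$, to coalescing Brownian motions on the circle. These are standard Brownian motions started from the $\alpha_j$, which move independently until they meet modulo $2\pi$ and together afterwards.
\end{theorem}

Our last result concerns geodesic networks.

\begin{theorem}\label{thm:four}
For all sufficiently small $\gamma$, there a.s.\ exist two points joined by four $D_h$-geodesics which are pairwise disjoint apart from their endpoints.
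\end{theorem}

No such pair exists in the Brownian sphere \cite[Theorem 1.5]{MQ20} or in the directed landscape \cite[Theorem 1.1]{Dau23}. Thus the list of geodesic networks of $\gamma$-LQG depends on $\gamma$, a possibility raised in \cite[Conjecture 1.6]{Dau23}.

\subsection{Proof outline}

Kavvadias \cite{Kav25} showed that $D_h$ converges to the Euclidean metric as $\gamma\to0$. In Section \ref{sec:euclid} we prove a quantitative version with the Gaussian Poincar\'e inequality, in the spirit of the variance bounds of \cite{DDDF20}. It shows that a geodesic to $0$ turns very little at any one scale.

These small turns accumulate. At scale $\varepsilon$, distances are close to $\varepsilon^{-\omega}$ times Euclidean distances, where $\omega\sim(d_\gamma-2)/2$. So the gradient of $D_h(1,\cdot)$ at that scale has size $\varepsilon^{-\omega}$, and it points along the geodesic. Its spatial average is the gradient at scale one, which has size $1$. This forces $\EE\cos\Theta_t(0)\approx e^{-\omega t}$, which identifies the limit of one geodesic as a Brownian motion. For two geodesics, reflection positivity of the GFF shows that the infinitesimal covariance is non-positive. A positive definite kernel on the circle which is non-positive off the diagonal vanishes almost everywhere, and Theorem \ref{thm:flow} follows (Section \ref{sec:flow}). The limit is the circle version of Arratia's flow \cite{Arr79}. Norris and Turner \cite{NT12} found the same limit for the Hastings--Levitov growth model.

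In Section \ref{sec:lower} we trap $k$ geodesics in disjoint channels over successive blocks of scales. A second moment argument then gives the lower bound in Theorem \ref{thm:main}, and also Theorem \ref{thm:four}.

The upper bound (Section \ref{sec:upper}) needs more, since geodesics which merge in the scaling limit could in fact stay disjoint at a microscopic angle. Strong confluence \cite{BK25} lets us replace the centre of a star by a deterministic point, and it leaves only boundedly many ways for the arms to end. Two nearby disjoint arms then have one of boundedly many interfaces between them. The position of an arm is essentially determined by the field further out, and that of an interface by the field further in. This makes it very costly for them to stay close for long.

\textbf{Notational comments.} Let $B_r(z)$ be the Euclidean ball, and let $2B$ be the ball concentric with $B$ of twice the radius. Put $C_t=\partial B_{e^{-t}}(0)$, and let $\An(t,u)$ be the open annulus between $C_t$ and $C_u$. Limits and $o(1)$ terms refer to $\gamma\to0$ unless stated otherwise. Constants $c,C$ do not depend on $\gamma$, while $c_\gamma,C_\gamma$ may. Throughout,
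\[
Q=\frac2\gamma+\frac\gamma2,\qquad \omega=1-\xi Q,\qquad \ell=\lceil10\log\gamma^{-1}\rceil,\qquad \eta=\gamma^{1/4},\qquad \zeta=\gamma^{1/10}.
\]
Note that $\ell\zeta\to0$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian free field}

We write $h_r(z)$ for circle averages and normalise $h_1(0)=0$. Modulo additive constants, the law of $h$ is invariant under Euclidean similarities. Let $\cF_t$ and $\cG_t$ be generated by $h$, modulo additive constants, on $\{|z|\ge e^{-t}\}$ and on $\{|z|\le e^{-t}\}$ respectively. We have the standard expansion
\begin{equation}\label{eq:fourier}
h(e^{-t+i\theta})=h_{e^{-t}}(0)+\sum_{m\ge1}m^{-1/2}\big(X_m(t)\cos m\theta+X'_m(t)\sin m\theta\big).
\end{equation}
Here the first term is a Brownian motion, $X_m$ and $X_m'$ are Ornstein--Uhlenbeck processes with covariance $e^{-m|t-t'|}$, and all of these are independent. In particular, scaling acts ergodically and $\bigcap_t\cG_t$ is trivial. Define
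\[
\Tame_t=\Big\{\sum_{m\ge1}e^{-m}\big(X_m(t)^2+X'_m(t)^2\big)\le\gamma^{-1}\Big\}\in\cF_t\cap\cG_t .
\]

\begin{lemma}\label{lem:mix}
The following hold for small $\gamma$.
\begin{enumerate}
\item[(a)] On $\Tame_t$, conditioning on $\cF_t$ changes the law on $\cG_{t+\ell}$ by at most $\gamma^5$ in total variation. So does conditioning on $\cG_t$ for the law on $\cF_{t-\ell}$.
\item[(b)] For finite $I\subseteq\ZZ$, we have $\PP(\bigcap_{t\in I}\Tame_t^c)\le\gamma^{5|I|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $\cF_t$, the variable $X_m(t+\ell)$ has mean $e^{-m\ell}X_m(t)$ and variance $1-e^{-2m\ell}$. On $\Tame_t$, the total relative entropy of these laws with respect to the stationary ones is $O(e^{-2\ell}/\gamma)$. Pinsker's inequality, the Markov property and reversibility give (a). The matrix $(e^{-m|t-t'|})_{t,t'\in I}$ has norm at most $3$. So the sum $\Sigma$ over $t\in I$ of the series defining $\Tame_t$ satisfies $\EE e^{c\Sigma}\le C^{|I|}$, which gives (b).
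\end{proof}

\subsection{The $\gamma$-LQG metric $D_h$}

By \cite{DDDF20,DFGPS20,GM21}, $D_h$ is a geodesic metric which induces the Euclidean topology and has compact closed balls. It has the following properties.
\begin{itemize}
\item \emph{Locality.} For open $U$, the internal metric $D_h(\cdot,\cdot;U)$ is determined by $h|_U$.
\item \emph{Weyl scaling.} Almost surely, for all continuous $f$, lengths for $D_{h+f}$ are obtained by integrating $e^{\xi f}$ against $D_h$-length.
\item \emph{Similarities.} If $\varphi$ is a fixed similarity of ratio $r$ and $\varphi(0)=z$, then $D_h(\varphi(\cdot),\varphi(\cdot))=r^{\xi Q}e^{\xi h_r(z)}D_{h'}$, where $h'=h\circ\varphi-h_r(z)$ has the law of $h$.
\end{itemize}
Rotations and reflections are allowed here, since the approximation defining $D_h$ commutes with them. The unit of distance at $C_t$ is
\[
\Lambda_t=e^{-\xi Qt}e^{\xi h_{e^{-t}}(0)}.
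\]

By \cite{DG19,DG20}, we have $c\gamma^{4/3}/\log\gamma^{-1}\le d_\gamma-2\le\gamma^2/2+\sqrt2\gamma$ for small $\gamma$. As $\omega=(d_\gamma-2-\gamma^2/2)/d_\gamma$, this gives
\begin{equation}\label{eq:omega}
2\omega\sim d_\gamma-2,\qquad \omega\le\gamma,\qquad \gamma^{7/5}=o(\omega).
\end{equation}

\begin{proposition}[{\cite[Theorems 1.7, 1.8 and Section 3]{DFGPS20}}]\label{prop:est}
Fix $\gamma\in(0,2)$.
\begin{enumerate}
\item[(a)] Let $\chi<\xi(Q-2)$ and $\chi'>\xi(Q+2)$. Almost surely, $|x-y|^{\chi'}\le D_h(x,y)\le|x-y|^\chi$ for all sufficiently close $x,y$ in any given compact set.
\item[(b)] If $U$ is open and connected and $K\subseteq U$ is compact, then the $D_h(\cdot,\cdot;U)$-diameter of $K$ has finite moments of all orders in $(0,4d_\gamma/\gamma^2)$. The distance across a fixed annulus has finite moments of all negative orders.
\end{enumerate}
\end{proposition}

\subsection{Confluence of geodesics}

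\begin{proposition}\label{prop:geo}
Fix $\gamma\in(0,2)$ and $a,b\in\CC$. The following hold almost surely.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.2]{MQ18} There is a unique geodesic from $a$ to $b$.
\item[(b)] \cite[Lemma 3.9]{GPS22} If $P\colon[0,T]\to\CC$ is a geodesic from $a$ and $t<T$, then $P|_{[0,t]}$ is the only geodesic between its endpoints.
\item[(c)] \cite[Theorem 1.7]{Gwy21} Any two points are joined by finitely many geodesics.
\item[(d)] (Strong confluence, \cite[Theorem 2]{BK25}.) If geodesics $P_n$ converge to a geodesic $P$ in the Hausdorff sense, then for large $n$, $P_n$ and $P$ coincide outside any given neighbourhood of the endpoints of $P$.
\end{enumerate}
\end{proposition}

\subsection{Coalescing Brownian motions}

The eigenfunction used in the next proof is classical; see \cite{HW96}.

\begin{lemma}\label{lem:BM}
Let $k\ge2$. There is a constant $A_k$ such that the following hold for coalescing Brownian motions on the circle and all $s\ge3$.
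\begin{enumerate}
\item[(a)] From any finite starting set, at least $k$ distinct particles remain at time $s$ with probability at most $A_ke^{-\lambda_ks}$.
\item[(b)] Let $\alpha_i=2\pi i/k$ and $\delta=1/(10k)$, and start particles at the points $\alpha_i\pm\delta$. With probability at least $A_k^{-1}e^{-\lambda_ks}$, particles with different indices $i$ modulo $k$ do not meet by time $s$, and for some $n\in\ZZ$ and all $i$, those with index $i$ end within $\delta/3$ of $\alpha_i+2\pi n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Modulo a common translation, $k$ independent particles perform a Brownian motion in the simplex $\{x_1<\dots<x_k<x_1+2\pi\}$ until they collide. The function $\prod_{i<j}\sin((x_j-x_i)/2)$ is positive in this simplex and vanishes on its boundary. It is proportional to $\det(e^{inx_j})$, with $n$ running from $-(k-1)/2$ to $(k-1)/2$. So it is the principal Dirichlet eigenfunction, with eigenvalue $\frac12\sum n^2=\lambda_k$. The survival probability is therefore at most $Ce^{-\lambda_ks}$. From a compact subset of the simplex, the probability of surviving and ending in a given open subset is at least $ce^{-\lambda_ks}$ for $s\ge1$.

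For (b), spend the first unit of time merging each pair and the last one steering the particles to their targets.

For (a), it remains to bound the $k$-th moment of $N_1$, where $N_u$ is the number of particles at time $u$. Neighbours at distance $g$ are still apart at time $u$ with probability at most $Cgu^{-1/2}$. So $\EE N_u\le1+Cu^{-1/2}$ from any start. Hence $\PP(N_u\ge n)\le1/2$ when $n\ge4$ and $u=C'n^{-2}$. By the Markov property, $\PP(N_1\ge n)\le2^{-\lfloor n^2/C'\rfloor}$.
\end{proof}

\section{The metric is nearly Euclidean at every scale}\label{sec:euclid}

\subsection{A concentration estimate}

The metric is defined up to a deterministic factor, which does not affect geodesics. We fix this factor as follows.

\begin{proposition}\label{prop:euclid}
The factor can be chosen, as a function of $\gamma$, so that for all fixed $p,R\ge1$,
\[
\Big\|\sup_{x,y\in B_R(0)}\big|D_h(x,y)-|x-y|\big|\Big\|_{L^p}=O(\gamma^{1/3}).
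\]
\end{proposition}
\begin{proof}
We may assume that $p\ge24$. Let $S=(-1,1)^2$, let $Y$ be its diameter for $D_h(\cdot,\cdot;S)$, and let $U=D_h(0,\frac{1+i}2;S)$. For now, normalise so that $\EE U=1$.

\emph{Step 1. Small squares.} Let $S'=z+2^{-n}S$ be one of the $4^n$ dyadic subsquares of level $n$. Its internal diameter $Y_{S'}$ equals $2^{-n\xi Q}e^{\xi h_{2^{-n}}(z)}$ times the variable $Y$ for the rescaled field $h'$. The variance of $h_{2^{-n}}(z)$ is $O(n+1)$, and so is its covariance with $h'$ on $S$. The Cameron--Martin formula and Weyl scaling give
\[
\|Y_{S'}\|_p\le2^{-n\xi Q}e^{C\xi^2(n+1)}\|Y\|_p .
\]
So for small $\gamma$, the maximum $M_n$ of $Y_{S'}$ over the squares of level $n$ satisfies
\begin{equation}\label{eq:Mn}
\|M_n\|_p\le C2^{-n/2}\|Y\|_p .
\end{equation}
The same argument applies with $U$, or one of its three rotations, in place of $Y$. Every point of $S$ can be reached through the centres of nested dyadic squares. Summing over the levels gives $\|Y\|_p\le C\|U\|_p$, which is finite by Proposition \ref{prop:est}(b).

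\emph{Step 2. Fluctuations.} Fix $x,y\in S$ and let $F=D_h(x,y;S)$. Let $\nu$ be a weak limit of the length measures of a minimising sequence of paths. It has mass $F\le M_0$. A path within $\varepsilon$ of minimal has length at most $M_n+\varepsilon$ in each closed square of level $n$, since it could otherwise be shortened. So $\nu$ gives mass at most $CM_n$ to every ball of radius $2^{-n}$. On $\overline S$, the covariance $G$ of $h$ satisfies $G(u,v)\le C+\log|u-v|^{-1}$. Therefore
\[
\iint G\,d\nu\,d\nu\le C\Big(\sum_{n\ge0}M_n\Big)^2 .
\]
Write $h=\sum g_i\phi_i$, where the $g_i$ are independent standard Gaussians and the $\phi_i$ form a smooth orthonormal basis of the Cameron--Martin space. By Weyl scaling, $F$ is a locally Lipschitz function of $(g_1,\dots,g_m)$. Moreover $F(h+t\phi_i)\le\int e^{\xi t\phi_i}d\nu$, with equality at $t=0$. So at points of differentiability, $\partial_iF=\xi\int\phi_i\,d\nu$ and $|\nabla F|^2\le\xi^2\iint G\,d\nu\,d\nu$.

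Apply the $L^p$ Gaussian Poincar\'e inequality $\|F-\EE F\|_p\le C\|\nabla F\|_p$ \cite{Pis86} in the first $m$ coordinates, and let $m\to\infty$ using backward martingale convergence. With \eqref{eq:Mn}, we obtain
\begin{equation}\label{eq:poinc}
\|F-\EE F\|_p\le C\xi\|Y\|_p .
\end{equation}
Taking $F=U$ gives $\|Y\|_p\le C+C\xi\|Y\|_p$. Hence $\|Y\|_p\le C$ for small $\gamma$.

\emph{Step 3. The mean.} Use \eqref{eq:poinc} for the $O(\gamma^{-4})$ pairs of points in a net of mesh $\gamma$, and use \eqref{eq:Mn} to pass from the net to all points. This gives
\[
\Big\|\sup_{x,y\in S}\big|D_h(x,y;S)-\EE D_h(x,y;S)\big|\Big\|_p\le C\gamma^{1/2}.
\]
Let $\mu\le C$ be the minimum of $\EE D_h(0,y;S)$ over $|y|=1/2$, attained at $y_0$. We have
\[
\min_{|y|=1/2}D_h(0,y;S)\le D_h(0,y_0)\le D_h(0,y_0;B_2(0))\le D_h(0,y_0;S),
\]
so all four quantities are within $C\gamma^{1/2}$ of $\mu$ in $L^p$. Cut $[0,\frac{1+i}2]$ into eight equal pieces. A similarity taking $[0,y_0]$ to one of them takes $B_2(0)$ into $S$. Thus $1=\EE U\le C(\mu+\gamma^{1/2})$, and $\mu\ge c$.

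We now renormalise so that $\mu=1/2$, which changes the above bounds by a bounded factor. For $x,y\in B_R(0)$ and $r=2|x-y|$, the distance $D_h(x,y)$ is $r^{1-\omega}e^{\xi h_r(x)}$ times a copy of $D_h(0,y_0)$. By H\"older's inequality and $\omega\le\gamma$, we get $\|D_h(x,y)-|x-y|\|_p\le C\gamma^{1/2}$. A second net argument costs a factor $\gamma^{-4/p}\le\gamma^{-1/6}$ and completes the proof.
\end{proof}

\subsection{Flat annuli and rays}

From now on $\gamma$ is small, and the indices of the circles $C_t$ are integers. Put $\sigma_t=e^t\Lambda_t$ and $A=\An(t-2,t+\ell+2)$. Let $\Flat_t$ be the event that:
\begin{enumerate}
\item[(F1)] $|\sigma_u/\sigma_t-1|\le\eta$ for $t\le u\le t+\ell+1$;
\item[(F2)] $D_h(x,y;A)\ge \sigma_t\big(|x-y|-\eta(|x|+|y|)\big)$ for all $x,y\in A$;
\item[(F3)] $D_h(x,y;A)\le \sigma_t\big(|x-y|+\eta(|x|+|y|)\big)$ whenever $[x,y]\subseteq\An(t-1,t+\ell+1)$.
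\end{enumerate}
This event is determined by the field in $A$ modulo constants, and
\begin{equation}\label{eq:flat}
\PP(\Flat_t^c)=O(\gamma^p)\quad\text{for every fixed }p .
\end{equation}
To see this, apply Proposition \ref{prop:euclid} and Markov's inequality, with threshold $\gamma^{0.3}$, at the $O(\ell)$ scales involved. At these scales $\log(\sigma_u/\sigma_t)$ is Gaussian with mean $O(\gamma\ell)$ and variance $O(\gamma^2\ell)$. This gives (F1) and (F2). For (F3), cut $[x,y]$ into pieces whose length is about a tenth of their distance to $0$, the last one possibly shorter. The geodesic between the ends of each piece stays in $A$, and the errors sum to $O(\gamma^{0.3})\sigma_t(|x|+|y|)$.

A \emph{$t$-ray} is a path which starts at a point $a$ with $|a|\ge e^{-t}$, ends at its first visit to $C_{t+\ell}$, and has length at most $D_h(a,C_{t+\ell})+10\Lambda_{t+\ell}$. The set of $t$-rays is $\cF_{t+\ell}$-measurable. Paths carry a continuous determination of the argument, and $\theta_t(P)$ denotes its value at the first visit of $P$ to $C_t$.

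\begin{lemma}\label{lem:ray}
The following hold on $\Flat_t$, for paths starting on or outside $C_t$.
\begin{enumerate}
\item[(a)] A $(t+1)$-ray, or a geodesic which reaches $C_{t+\ell}$, becomes a $t$-ray when stopped at $C_{t+\ell}$.
\item[(b)] Let $P$ be a $t$-ray, or a geodesic ending on or inside $C_{t+\ell}$, and let $x$ be its first point on $C_t$. After $x$, it stays within $\zeta e^{-t}/10$ of $[0,x]$. Between $x$ and its last visit to $C_t$, it stays within $\zeta e^{-t}/10$ of $x$. In particular $|\theta_{t+1}(P)-\theta_t(P)|\le\zeta$.
\item[(c)] Along a shortest path to $C_{t+\ell}$, the argument moves by at most $\ell\zeta$ after the first visit to $C_t$.
\item[(d)] Let $P$ be a geodesic to $0$ with $\theta_t(P)\le\alpha-2\zeta$, and let $u>t$. Then some geodesic $P'$ from $e^{-t+i\alpha}$ to $0$, with initial argument $\alpha$, satisfies $\theta_u(P)\le\theta_u(P')$. The mirror statement also holds.
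\item[(e)] A path from $C_t$ which visits $C_{t-1}$ and later $C_{t+\ell}$ can be shortened by at least $\Lambda_t/2$, by replacing its part up to that visit to $C_{t+\ell}$ with a path in $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (F1) and (F3), applied to short chords, the circle $C_{t+\ell}$ has $D_h$-diameter at most $4\Lambda_{t+\ell}$. Also $10\Lambda_{t+\ell+1}\le4\Lambda_{t+\ell}$. This gives (a).

For (b), the part of a $t$-ray after $x$ is again a $t$-ray, so it has length at most $(1+3\eta)\Lambda_t$. By (F2) it cannot reach $C_{t-1}$, and each of its points $y$ satisfies $|x-y|+|y|\le(1+C\eta)|x|$. Thus $y$ is within $C\eta^{1/2}|x|$ of $[0,x]$. If the ray returns to $C_t$ after $y$, then in the same way $|x-y|+|x|\le(1+C\eta)|x|$. For a geodesic, any later excursion outside $C_{t+\ell}$ has length at most $4\Lambda_{t+\ell}$, so it stays in $B_{10e^{-t-\ell}}(0)$. This proves (b).

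For a shortest path to $C_{t+\ell}$, the inequality $|x-y|+|y|\le(1+C\eta)|x|$ holds with $x$ the first point on $C_u$, for each $t\le u<t+\ell$. This proves (c).

For (d), take any geodesic $P'$ from $e^{-t+i\alpha}$ to $0$. Consider the parts of $P$ and $P'$ from the last visit to $C_t$ to the first visit to $C_u$. In logarithmic coordinates they cross a strip, and by (b), the part of $P$ starts strictly below that of $P'$. If $\theta_u(P')<\theta_u(P)$, they meet. In that case, make $P'$ follow $P$ from the meeting point on.

In (e), the part to be replaced has length at least $2\Lambda_t$ by (F2). By (F3), its endpoints are joined in $A$ by a path of length at most $(1+4\eta)\Lambda_t$.
\end{proof}

We shall use two consequences of (e). On $\Flat_t$, the geodesics from $C_t$ to $0$ are determined by $\cG_{t-2}$. On $\bigcap_{t=0}^T\Flat_t$, the $T$-rays starting on $C_0$ are determined by the field in $\An(-2,T+\ell+2)$.

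\subsection{Near ties are unlikely}

The next lemma is a quantitative form of the bump function argument used in \cite{MQ18} to prove uniqueness of geodesics. For a ball $B$, let $\psi_B\colon\CC\to[0,1]$ be a rescaled copy of a fixed smooth function, equal to $1$ on $B$ and supported in $2B$.

\begin{lemma}\label{lem:bump}
Fix a point $a$, a compact set $K$, a ball $B$ and $\vartheta>0$. Let $\Lambda$ be a constant multiple of $e^{\xi h_r(z)}$, where $\partial B_r(z)$ is a fixed circle disjoint from $2B$. Consider the paths from $a$ to $K$ of length at most $D_h(a,K)+\vartheta\Lambda$. Let $E$ be the event that one of them avoids $2B$ and another has length at least $\Lambda$ inside $B$. Given the field outside $2B$ modulo constants, $E$ has probability at most $C\vartheta/\xi$.
\end{lemma}
\begin{proof}
We may assume that $\vartheta\le1/4$. Condition on everything except the coefficient $g$ of $\psi_B$, which is Gaussian with a universal variance. The infimal length $L_*$ of paths from $a$ to $K$ avoiding $2B$ does not depend on $g$.

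Suppose that $E$ holds at two values $g'<g$. At $g$, some path of length at most $L_*+\vartheta\Lambda$ has length at least $\Lambda$ in $B$. At $g'$ this path is shorter by at least $\Lambda(1-e^{-\xi(g-g')})$, while $D_h(a,K)\ge L_*-\vartheta\Lambda$. So $1-e^{-\xi(g-g')}\le2\vartheta$, and $g-g'\le4\vartheta/\xi$.
\end{proof}

For $|a|\ge e^{-t}$, let $\Tie_t(a)\in\cF_{t+\ell+2}$ be the event that $\Flat_t$ holds and that two $t$-rays from $a$ have values of $\theta_t$ more than $10\zeta$ apart modulo $2\pi$.

\begin{lemma}\label{lem:tie}
We have $\PP(\Tie_t(a)\mid\cF_t)\le\gamma^5$.
\end{lemma}
\begin{proof}
Take $O(1/\zeta)$ balls of radius $\zeta e^{-t}$, with centres spaced at most $\zeta e^{-t}/10$ apart on the circle of radius $e^{-t}/2$. On $\Tie_t(a)$, Lemma \ref{lem:ray}(b) and (F2) show that for one of these balls $B$, one ray has length at least $\zeta\Lambda_t/3$ in $B$ and the other avoids $2B$. Both rays are within $20e^{-\ell}\Lambda_t$ of optimal. Lemma \ref{lem:bump} bounds the probability by $Ce^{-\ell}/(\xi\zeta^2)$.
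\end{proof}

Say that $a\in C_0$ is \emph{regular up to time $T$} if $\Flat_t\setminus\Tie_t(a)$ holds for $0\le t\le T$. When $T=O(1/\omega)$, this has probability $1-o(1)$ by \eqref{eq:omega}, \eqref{eq:flat} and Lemma \ref{lem:tie}. On this event, any two $T$-rays $P,P'$ from $a$ with the same initial argument satisfy
\begin{equation}\label{eq:regular}
|\theta_t(P)-\theta_t(P')|\le10\zeta\qquad(0\le t\le T).
\end{equation}
Indeed, this holds modulo $2\pi$ by Lemma \ref{lem:ray}(a), and each step changes the difference by at most $2\zeta$.

\section{Convergence to coalescing Brownian motions}\label{sec:flow}

In this section $T=T(\gamma)\ge0$ is an integer with $\omega T$ bounded.

\subsection{The mean direction of a geodesic}

\begin{proposition}\label{prop:cos}
We have $\EE e^{i\Theta_T(\alpha)}=e^{-\omega T}e^{i\alpha}+o(1)$.
\end{proposition}
\begin{proof}
By rotation and reflection symmetry, it suffices to show that $\EE\cos\Theta=e^{-\omega T}+o(1)$, where $\Theta=\Theta_T(0)$. We claim that, uniformly in $\varepsilon\in[e^{-T-\ell-2},e^{-T-\ell}]$,
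\begin{equation}\label{eq:grad}
\varepsilon^{\omega-1}\big(D_h(1,0)-D_h(1,\varepsilon)\big)-\cos\Theta\longrightarrow0\quad\text{in }L^2 .
\end{equation}
By \eqref{eq:omega}, the variance of $\xi h_\varepsilon(0)$ tends to $0$. So Proposition \ref{prop:euclid} shows that $\varepsilon^{\omega-1}D_h(0,\varepsilon)$ is bounded in $L^4$, and it is enough to prove convergence in probability.

Let $P$ and $P'$ be the geodesics from $1$ to $0$ and to $\varepsilon$. With probability $1-o(1)$, both begin with $T$-rays, and $\theta_T(P')=\Theta+O(\zeta)$ by \eqref{eq:regular}. Fix an integer $K\ge1$ and let $R=e^{K-T-\ell}$. Apply Lemma \ref{lem:ray}(b) at the next $O(\ell)$ scales, around $0$ for $P$ and around $\varepsilon$ for $P'$. With probability $1-o(1)$, we find points
\[
y=Re^{i(\Theta+o(1))}\in P,\qquad y'=\varepsilon+Re^{i(\Theta+o(1))}\in P' .
\]
The triangle inequality gives
\[
D_h(y,0)-D_h(y,\varepsilon)\le D_h(1,0)-D_h(1,\varepsilon)\le D_h(y',0)-D_h(y',\varepsilon).
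\]
By Proposition \ref{prop:euclid} at scale $\varepsilon$, both bounds equal $\varepsilon^{1-\omega}(\cos\Theta+O(e^{-K})+o(1))$ in probability. Letting $K\to\infty$ proves \eqref{eq:grad}.

Now choose $\varepsilon$ such that $n=1/(2\varepsilon)$ is an integer and $[\varepsilon,2\varepsilon]$ lies in the above range. For $0\le j<n$, apply \eqref{eq:grad} after the similarity which fixes $1$ and takes $j\varepsilon$ to $0$. Its ratio lies in $[1,2]$, so uniformly in $j$,
\[
\EE\big[D_h(1,j\varepsilon)-D_h(1,(j+1)\varepsilon)\big]=\varepsilon^{1-\omega}(\EE\cos\Theta+o(1)).
\]
The left sides sum to $\EE[D_h(1,0)-D_h(1,\frac12)]=\frac12+o(1)$. Since $\varepsilon^\omega=(1+o(1))e^{-\omega T}$, the result follows.
\end{proof}

\subsection{An approximate Markov property}

Let $\rho\ge2\zeta$ be such that $2\pi/\rho$ is an integer. On $\Flat_0$, the increments of $\Theta_T$ along $\alpha+\rho\ZZ$ are non-negative, by Lemma \ref{lem:ray}(d) and Proposition \ref{prop:geo}(a). They sum to $2\pi$ over one period. So rotation invariance gives, for $\delta>0$,
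\begin{equation}\label{eq:cont}
\PP\big(|\Theta_T(\alpha+\rho)-\Theta_T(\alpha)|>\delta\big)\le\rho/\delta+\PP(\Flat_0^c).
\end{equation}

The process $\Theta_t(\alpha)$ depends on the field near $0$, so we replace it by an adapted one. Let $Y_t^\alpha$ be the infimum of $\theta_t$ over the $t$-rays from $e^{i\alpha}$ with initial argument $\alpha$, or $\alpha$ if this infimum is not finite. It is $\cF_{t+\ell}$-measurable. By \eqref{eq:regular}, with probability $1-o(1)$ we have $|Y^\alpha_t-\Theta_t(\alpha)|\le10\zeta$ for all $t$ up to any time of order $1/\omega$.

\begin{lemma}\label{lem:restart}
Let $Y_t=(Y_t^{\alpha_1},\dots,Y_t^{\alpha_m})$, and let $\tau\le C/\omega$ be a stopping time for $(\cF_{t+\ell})_{t\ge0}$. For a bounded uniformly continuous $\phi$, put $\phi_T(y)=\EE\phi(\Theta_T(y_1),\dots,\Theta_T(y_m))$. Then
\[
\EE[\phi(Y_{\tau+T})\mid\cF_{\tau+\ell}]-\phi_T(Y_\tau)\longrightarrow0\quad\text{in probability.}
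\]
\end{lemma}
\begin{proof}
With probability $1-o(1)$, all the scales involved are tame and the $m$ starting points are regular throughout. Choose $\rho\in[10\ell\zeta,20\ell\zeta]$ with $2\pi/\rho\in\ZZ$. Start new geodesics to $0$ from the points of $C_{\tau+3\ell}$ with arguments $Y^{\alpha_j}_\tau$ and $Y^{\alpha_j}_\tau\pm\rho$.

On $\Flat_{\tau+3\ell}$, the geodesics from $C_{\tau+3\ell}$ are determined by $\cG_{\tau+2\ell}$. Apply Lemma \ref{lem:mix}(a) on each event $\{\tau=t\}$. It shows that, given $\cF_{\tau+\ell}$, the new geodesics have the law of geodesics from deterministic points, up to $o(1)$ in total variation. By \eqref{eq:cont}, the three with index $j$ have arguments within $o(1)$ of each other at $C_{\tau+3\ell+T}$, in probability.

The original geodesic reaches $C_{\tau+3\ell}$ within $(3\ell+10)\zeta$ of $Y_\tau^{\alpha_j}$. By Lemma \ref{lem:ray}(d), it stays between the outer two of these three. Finally, shifting time by $3\ell$ changes its argument by $o(1)$.
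\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By \eqref{eq:omega} and Lemma \ref{lem:ray}(b), it suffices to treat the processes $s\mapsto Y^\alpha_{\lfloor s/2\omega\rfloor}$.

\emph{Step 1. One particle.} Apply Lemma \ref{lem:restart} and Proposition \ref{prop:cos} with $\omega T\to0$. This verifies Aldous' tightness criterion \cite{Ald78} for $e^{iY^\alpha}$. The largest jump of $Y^\alpha$ on a bounded time interval tends to $0$ in probability. So the processes $Y^\alpha$ are themselves tight, and their limits are continuous.

Let $\mathcal D$ be a countable dense subgroup of $\RR$ containing $2\pi$ and the $\alpha_j$. Pass to a subsequence along which the processes converge jointly to a family $(X^\alpha)_{\alpha\in\mathcal D}$. By the same two results, $e^{s/2+iX^\alpha_s}$ is a martingale for the filtration of the whole family. Hence $X^\alpha$ is a continuous semimartingale. It\^o's formula shows that it has no drift and that $\langle X^\alpha\rangle_s=s$. So it is a Brownian motion in this filtration.

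\emph{Step 2. The covariance kernel.} The family is non-decreasing in $\alpha$, and $X^{\alpha+2\pi}=X^\alpha+2\pi$. Thus $\EE|X_u^\beta-X_u^\alpha|=|\beta-\alpha|$, and $\alpha\mapsto X^\alpha_u$ extends continuously in $L^2$ to all of $\RR$. By sandwiching between points of $\mathcal D$, the law of $(\Theta_{\lfloor u/2\omega\rfloor}(x),\Theta_{\lfloor u/2\omega\rfloor}(y))$ converges to that of $(X^x_u,X^y_u)$, locally uniformly in $(x,y)$. Define
\[
\kappa_u(\theta)=u^{-1}\EE\big[X^0_u(X^\theta_u-\theta)\big].
\]
This function is continuous, $2\pi$-periodic and bounded by $1$. By rotation invariance it is positive definite, so $\int_0^{2\pi}\kappa_u\ge0$.

\emph{Step 3. Reflection positivity.} Fix $\theta\in(0,2\pi)$ and let $T=\lfloor u/2\omega\rfloor$. Consider the paths from $e^{i\theta/2}$ to $C_{T+\ell}$ which are shortest within the open upper half-plane. Let $F(h)\in[-\pi,\pi]$ be the infimum of $\theta_T-\theta/2$ over these paths, or $0$ if there are none.

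Let $\bar h(z)=h(\bar z)$. Given the values of $h$ on $\RR$, the restrictions of $h$ and $\bar h$ to the upper half-plane are independent and have the same law, modulo constants. Therefore $\EE[F(h)F(\bar h)]\ge0$.

Suppose that $e^{i\theta/2}$ is regular up to time $T$, and that $\Theta_t(\theta/2)$ stays in a fixed compact neighbourhood of $\theta/2$ in $(0,\pi)$ for $t\le T$. By Step 1, this fails with probability at most $Ce^{-c/u}+o(1)$. By \eqref{eq:regular} and Lemma \ref{lem:ray}(b),(c), the unconstrained shortest paths then stay in the upper half-plane. So $F(h)=\Theta_T(\theta/2)-\theta/2+o(1)$. In the same way, $F(\bar h)=-(\Theta_T(-\theta/2)+\theta/2)+o(1)$ outside an event of the same probability. Letting $\gamma\to0$ gives $u\kappa_u(\theta)\le Ce^{-c/u}$. Hence
\begin{equation}\label{eq:neg}
\limsup_{u\to0}\kappa_u(\theta)\le0\qquad(0<\theta<2\pi).
\end{equation}
Since $|\kappa_u|\le1$ and $\int\kappa_u\ge0$, it follows that $\kappa_u\to0$ in $L^1(0,2\pi)$ as $u\to0$.

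\emph{Step 4. Conclusion.} Take $\alpha<\beta<\alpha+2\pi$ in $\mathcal D$. The gap $G=X^\beta-X^\alpha$ is a continuous martingale in $[0,2\pi]$, so it is absorbed at the endpoints. Write $d\langle X^\alpha,X^\beta\rangle_s=q_s\,ds$ with $|q_s|\le1$. By Lemma \ref{lem:restart} and Step 2, the conditional expectation of $\int_s^{s+u}q_v\,dv$ at time $s$ is $u\kappa_u(G_s)$. So for every bounded progressive process $H$ which vanishes after a fixed time,
\begin{equation}\label{eq:bracket}
\EE\int H_sq_s\,ds=\lim_{u\to0}\EE\int H_s\kappa_u(G_s)\,ds .
\end{equation}
By \eqref{eq:neg} and Fatou's lemma, $q\le0$ almost everywhere on $\{0<G<2\pi\}$. On this set, $d\langle G\rangle_s\ge2\,ds$. The occupation times formula now shows that the mean occupation measure of $G$ is absolutely continuous on $(0,2\pi)$. As $\kappa_u\to0$ boundedly in $L^1$, \eqref{eq:bracket} gives $q=0$ on $\{0<G<2\pi\}$.

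Thus the $X^\alpha$ are Brownian motions in a common filtration. Any two are orthogonal until they meet modulo $2\pi$, and they stay together afterwards. By L\'evy's characterisation, applied between successive meetings, they are coalescing Brownian motions.
\end{proof}

\section{Constructing geodesic stars}\label{sec:lower}

In this section and the next, $k\ge2$. Given $s>0$, we divide the scales into blocks by setting
\[
T=\lceil s/2\omega\rceil,\qquad L=T+6\ell,\qquad t_j=3\ell+5+jL,\qquad r_j=e^{-t_j}\qquad(j\in\ZZ).
\]
By \eqref{eq:omega}, $L\sim s/(d_\gamma-2)$. The \emph{core} of block $j$ is the interval $[t_j+3\ell,t_{j+1}-3\ell]$, of length $T$. Consecutive cores are linked by the events
\[
J_j=\bigcap_{|t-t_j|\le3\ell}\Flat_t .
\]
On $J_j$, a geodesic to $0$ turns by at most $6\ell\zeta=o(1)$ between the two cores.

\subsection{Trapping $k$ geodesics}

Fix directions $\alpha_1<\dots<\alpha_k<\alpha_{k+1}=\alpha_1+2\pi$, and constants $\delta,\delta'>0$ such that consecutive directions differ by more than $10\delta$. Let $\Trap$ be the event that $\Flat_t$ holds for $0\le t\le T$, and that the $T$-rays starting on $C_0$ have the following two properties.
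\begin{itemize}
\item If $P$ starts at argument $\alpha_i+\delta$ and $P'$ at $\alpha_{i+1}-\delta$, then $\theta_t(P')-\theta_t(P)\ge\delta'$ for $0\le t\le T$.
\item There is an $n\in\ZZ$ such that, for all $i$, every $P$ starting at $\alpha_i\pm\delta$ has $|\theta_T(P)-\alpha_i-2\pi n|\le\delta/2$.
\end{itemize}
Let $\Trap_j$ be this event rescaled to the core of block $j$. It is determined by the field in $\An(t_j+\ell,t_{j+1}-\ell)$. Suppose that $\PP(\Trap)\ge2p$ for all small $\gamma$, where $p>0$ is a constant, and put
\[
b=L^{-1}\log p^{-1}.
\]

Define
\[
H_j=\Tame_{t_j}\cap\{\PP(J_j^c\mid\cF_{t_j})\le\gamma\},\qquad E_j=H_j\cap J_j\cap\Trap_j\cap H_{j+1}.
\]
We have $\PP(H_j)\to1$ by \eqref{eq:flat}. Since $\Trap_j\cap H_{j+1}\in\cG_{t_j+\ell}$, Lemma \ref{lem:mix}(a) gives $\PP(E_j\mid\cF_{t_j})\ge p$ on $H_j$. Let $v_j=1/\PP(E_j\mid\cF_{t_j})$ on $E_j$, and let $v_j=0$ otherwise. Then
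\begin{equation}\label{eq:vj}
0\le v_j\le1/p,\qquad\EE[v_j\mid\cF_{t_j}]=\ind_{H_j}.
\end{equation}
By the Markov property, $v_j$ depends only on the field in the closure of $\An(t_j-3\ell-2,t_{j+1})$.

Define $v_j(z)$ and $H_j(z)$ in the same way around a point $z$, and let $W_n(z)=\prod_{j=0}^nv_j(z)$. As $E_j\subseteq H_{j+1}$, the conditional mean of $W_n(z)$ given the field outside $B_{r_0}(z)$ is $\ind_{H_0(z)}$.

\begin{lemma}\label{lem:weights}
The following hold with constants independent of $n$ and $\gamma$.
\begin{enumerate}
\item[(a)] For $|z-z'|\le2$, we have $\EE[W_n(z)W_n(z')]\le C|z-z'|^{-b}$.
\item[(b)] Suppose that $W_n(z)>0$. Let $P_1,\dots,P_k$ be geodesics to $z$ which first meet $\partial B_{e^{-5}}(z)$ within angle $\delta/2$ of $\alpha_1,\dots,\alpha_k$. Then each $x\in P_i$ with $r_n\le|x-z|\le e^{-6}$ is at Euclidean distance at least $c|x-z|$ from the other $k-1$ geodesics.
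\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $m$ satisfy $2r_{m+1}<|z-z'|\le2r_m$. Bound $v_j(z')$ by $1/p$ for $j\le m+1$, and bound $v_j(z)$ by $1/p$ for $|j-m|\le1$. The remaining factors fall into three groups. Those with $j\ge m+2$ depend on the field in one of the disjoint balls $B_{r_{m+1}}(z)$ and $B_{r_{m+1}}(z')$. The factors $v_j(z)$ with $j\le m-2$ depend on the field outside $B_{r_{m-1}}(z)$, a ball which contains the other two. Integrate out the three groups in this order using \eqref{eq:vj}, starting each time from the largest $j$. The result is at most $p^{-m-4}\le C|z-z'|^{-b}$.

(b) By $J_0$, the geodesic $P_i$ enters the first core within $\delta-2\zeta$ of $\alpha_i$. By Lemma \ref{lem:ray}(a),(d), throughout this core its argument lies between those of two rays started at $\alpha_i\pm\delta$. So the $k$ arguments stay $\delta'$ apart, and each leaves the core within $\delta/2$ of $\alpha_i$ modulo $2\pi$. Iterate this over the blocks. Lemma \ref{lem:ray}(b) handles the points between consecutive circles.
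\end{proof}

\begin{proposition}\label{prop:lower}
Fix $\beta>0$. For small $\gamma$, with positive probability,
\[
\dim_{\Euc}\fS_k\ge2-(\lambda_k+\beta)(d_\gamma-2).
\]
\end{proposition}
\begin{proof}
Take $\alpha_i$ and $\delta$ as in Lemma \ref{lem:BM}(b), and let $s\ge3$. That lemma, Theorem \ref{thm:flow} and \eqref{eq:regular} show that for small enough $\delta'$ we can take $p=e^{-\lambda_ks}/(4A_k)$. So if $s$ is large, then $b<(\lambda_k+\beta)(d_\gamma-2)$ for small $\gamma$.

Consider the measures $W_n(z)\,dz$ on the unit square. Their mean mass is at least $1/2$. For each $a<2-b$, their mean $a$-energy is bounded in $n$, by Lemma \ref{lem:weights}(a). By the Paley--Zygmund and Markov inequalities, with positive probability they have a non-zero subsequential limit of finite $a$-energy. Its support has dimension at least $a$.

A point $z$ in this support is a limit of points $z_n$ with $W_n(z_n)>0$, along a subsequence. Choose geodesics from $z_n+e^{-5+i\alpha_j}$ to $z_n$ for $1\le j\le k$, and extract uniform limits. By Lemma \ref{lem:weights}(b), near $z$ the limiting geodesics meet only at $z$. So $z\in\fS_k$.
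\end{proof}

\subsection{Four disjoint geodesics}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Take $k=4$, $\alpha_j=2\pi j/5$ for $1\le j\le4$, $\delta=10^{-5}$ and $s=1$. Add to $\Trap$ the requirement that the rays from $\alpha_j\pm\delta$ satisfy $|\theta_t-\alpha_j|\le2\delta$ for $0\le t\le T$. Its probability is still bounded below, by Theorem \ref{thm:flow}. So the construction above applies, with $b=o(1)$. In Lemma \ref{lem:weights}(b), the geodesic $P_j$ now stays in the cone of half-angle $3\delta$ about the direction $\alpha_j$, down to distance $r_n$ from $z$.

\emph{Step 1. Four routes.} Join two distant unit discs $O,O'$ by four long, thin, disjoint corridors. The $j$-th one leaves $O$ at argument $\alpha_j$ and enters $O'$ at argument $\alpha_{5-j}$. Let $B_j$ be a small ball covering a cross-section halfway along it. Choose a smooth compactly supported $f\ge0$ which vanishes on the discs and corridors. Take it so large just outside them that near-shortest paths for $e^f|dz|$ stay in a thin neighbourhood of their union. Then add non-negative multiples of the $\psi_{B_j}$ to $f$, so that the four routes between the centres of the discs have equal length.

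Let $\tau$ be uniform on $[-1,1]^3$ and independent of $h$, and put
\[
\tilde h=h+\xi^{-1}\Big(f+\sum_{j=1}^3\tau_j\psi_{B_j}\Big).
\]
Let $\sL_j(z,w)$ be the infimal $D_{\tilde h}$-length of a path from $z$ to $w$ which avoids $2B_l$ for all $l\ne j$. It does not depend on $\tau_l$ for $l\neq j$.

Compare paths with their polygonal approximations of mesh $\zeta$. By Proposition \ref{prop:euclid} and Weyl scaling, these infima converge in probability, uniformly, to their Riemannian counterparts, and minimisers are close to Riemannian near-minimisers. So there are small fixed discs $Z,Z'$ about the centres of $O,O'$, and an event $\Omega\in\sigma(h)$ with $\PP(\Omega)\to1$, on which the following hold for all $z\in Z$, $w\in Z'$ and $\tau$.
\begin{enumerate}
\item[(i)] $D_{\tilde h}(z,w)=\min_j\sL_j(z,w)$.
\item[(ii)] The minimisers for $\sL_j(z,w)$ stay close to the $j$-th route. From their first visit to $\partial B_{e^{-5}}(z)$, travelling towards $z$, they are $D_h$-geodesics, and this visit is within angle $\delta/2$ of $\alpha_j$. The same holds at $w$, with $\alpha_{5-j}$.
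\item[(iii)] For $j\le3$, the map $\tau_j\mapsto\sL_j(z,w)$ is increasing and uniformly bi-Lipschitz. It takes the value $\sL_4(z,w)$ in $[-\frac12,\frac12]$.
\item[(iv)] $D_h(x,y)\ge c_\gamma|x-y|^{1.1}$ for $x,y\in O\cup O'$.
\end{enumerate}
The last property comes from Proposition \ref{prop:est}(a).

\emph{Step 2. First moment.} Put $\varepsilon=r_n^{1.1}$. Let $I(z,w)$ be the event that $\Omega$ holds and $|\sL_j(z,w)-\sL_4(z,w)|\le\varepsilon$ for $j\le3$. Define
\[
\Xi_n=\varepsilon^{-3}\int_Z\int_{Z'}W_n(z)W_n(w)\ind_{I(z,w)}\,dw\,dz .
\]
By (iii), $\PP(I(z,w)\mid h)\asymp\varepsilon^3$ on $\Omega$. The variable $\iint W_n(z)W_n(w)$ has mean at least $c$. Its second moment is at most $C$, by the proof of Lemma \ref{lem:weights}(a) applied in each disc. Since $\PP(\Omega)\to1$, we get $\EE\Xi_n\ge c$.

\emph{Step 3. Second moment.} Let $r=\max(|z-z'|,|w-w'|)$. We claim that
\begin{multline}\label{eq:four}
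\EE\big[W_n(z)W_n(z')W_n(w)W_n(w')\ind_{I(z,w)\cap I(z',w')}\big]\\
\le C_\gamma\varepsilon^6r^{-3.3}|z-z'|^{-b}|w-w'|^{-b}.
\end{multline}
If $r\le1000r_n$, it suffices to use $\PP(I(z,w)\mid h)\le C\varepsilon^3$. Otherwise, assume by symmetry that $r=|z-z'|$.

Consider the four balls of radius $10^{-5}r$ centred at $z+re^{i\alpha_j}/100$. At most one of the four cones at $z'$ meets $B_{r/50}(z)$. The direction of a line through two of the centres differs from every $\alpha_j$ by at least $\pi/10$ modulo $\pi$. So this cone meets at most one of the doubled balls. Select three balls whose doubles avoid all the cones at $z'$. Let $g\in\RR^3$ be the coefficients in $h$ of the three associated bump functions, and condition on the rest of $h$.

Suppose that the integrand in \eqref{eq:four} is non-zero both at $(g,\tau)$ and at $(\hat g,\hat\tau)$. The minimisers from $z'$ to $w'$ avoid the three bumps, so the functions $\tau\mapsto\sL_j(z',w')$ are the same at $g$ and at $\hat g$. By (iii), $|\tau-\hat\tau|\le C\varepsilon$. One of the four routes from $z$ to $w$ also avoids the bumps, so its length is the same at $(g,\tau)$ and at $(\hat g,\tau)$. It follows that each $\sL_j(z,w)$ changes by at most $C\varepsilon$ between these two points. Each of the other three routes avoids two of the bumps, and by (iv) it has length at least $c_\gamma r^{1.1}$ in the remaining ball. As in the proof of Lemma \ref{lem:bump}, we get $\min(|g-\hat g|,1)\le C_\gamma\varepsilon r^{-1.1}$.

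So the integrand is non-zero with conditional probability at most $C_\gamma\varepsilon^6r^{-3.3}$. The factors which were not bounded by $1/p$ in the proof of Lemma \ref{lem:weights}(a) do not depend on $g$. Integrating them out proves \eqref{eq:four}. Since $2b+3.3<4$ for small $\gamma$, we obtain $\EE\Xi_n^2\le C_\gamma$.

\emph{Step 4. Conclusion.} With positive probability, $\Xi_n>0$ for infinitely many $n$. Take subsequential limits of the corresponding endpoints and minimisers. By (i), the four limits are $D_{\tilde h}$-geodesics between the same two points. By (ii) and Lemma \ref{lem:weights}(b), they are disjoint apart from their endpoints. Modulo constants, the law of $\tilde h$ is absolutely continuous with respect to that of $h$. So the event in the theorem has positive probability. It is scale invariant, and therefore has probability one.
\end{proof}

\section{The upper bound}\label{sec:upper}

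\subsection{Two consequences of strong confluence}

The first was noted in \cite[Section 6.1]{BK25}.

\begin{lemma}\label{lem:rational}
Almost surely, every $k$-star has $k$ arms which end at rational points.
\end{lemma}
\begin{proof}
Let $P$ be an arm starting from $z$. Only finitely many geodesics join its endpoints. For each of them, the set of times at which it agrees with $P$ is closed, so it has nowhere dense boundary. Choose an interior time $u$ outside all of these boundaries. Then there is an $\varepsilon>0$ such that every geodesic from $z$ to $P(u)$ agrees with $P$ on $[u-\varepsilon,u]$.

Take geodesics from $z$ to rational points tending to $P(u)$. A subsequence converges to a geodesic from $z$ to $P(u)$. By strong confluence, its terms eventually contain $P(u-\varepsilon/2)$. Replace their initial parts by $P|_{[0,u-\varepsilon/2]}$. The resulting geodesics are eventually disjoint from the other arms, except at $z$.
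\end{proof}

Let $A=\An(t-2,t+4)$, and let $A'$ be the closure of $\An(t-1,t+3)$. Given $\rho,\rho'\in(0,1/100)$, let $\Sep_t$ be the event that:
\begin{itemize}
\item if $P,P'\subseteq A'$ are disjoint geodesics of $D_h(\cdot,\cdot;A)$ and $P$ has Euclidean diameter at least $e^{-t-2}$, then some point of $P$ is at Euclidean distance at least $\rho e^{-t}$ from $P'$;
\item $D_h(x,y;A)\ge\rho'\Lambda_t$ for all $x,y\in A'$ with $|x-y|\ge\rho e^{-t}/8$.
\end{itemize}

\begin{lemma}\label{lem:sep}
We can choose $\rho,\rho'$, depending on $\gamma$, so that $\PP(\Sep_t)\ge1-\gamma$.
\end{lemma}
\begin{proof}
By scaling, take $t=0$. It suffices to show that a.s.\ the first condition holds for some $\rho$. If not, there are disjoint $P_n,P_n'$ as above which converge to internal geodesics $P\subseteq P'$, with $P$ non-trivial. Take a subarc of $P$ which is much shorter than $D_h(A',\partial A)$. It is the limit of subarcs of $P_n$, and also of subarcs of $P_n'$, and all of these are $D_h$-geodesics. By strong confluence, both $P_n$ and $P_n'$ eventually contain its midpoint. This is a contradiction.
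\end{proof}

Fix such $\rho,\rho'$, and put $\Good_m=\Sep_{t_m}\cap\bigcap_{|t-t_m|\le3}\Flat_t$.

\subsection{The probability that $k$ geodesics stay distinct}

\begin{proposition}\label{prop:arms}
There is a constant $A_k'$ such that the following holds. Fix $\beta\in(0,1/2)$ and $s\ge3$, and let $\gamma$ be small enough. Let $P_1,\dots,P_k$ be the geodesics to $0$ from fixed points $a_1,\dots,a_k\notin B_1(0)$. Then for all $m\ge2$,
\[
\PP\big(\Good_m,\ \text{the last points of }P_1,\dots,P_k\text{ on }C_{t_m}\text{ are distinct}\big)\le C_\gamma\big(A_k'e^{-(1-\beta)\lambda_ks}\big)^m .
\]
\end{proposition}
\begin{proof}
\emph{Step 1. Labels and borders.} The \emph{label} of a geodesic to $0$ which starts on or outside $C_{t_m-2}$ is its last point on $C_{t_m}$. By Proposition \ref{prop:geo}(b), geodesics with distinct labels contain disjoint crossings of $\An(t_m-1,t_m)$. On $\Good_m$, such crossings are $\rho e^{-t_m}$-separated in the Hausdorff metric. So there are at most $N$ labels, with $N$ depending only on $\gamma$. On $\Good_m$, we enumerate them in a $\cG_{t_m-5}$-measurable way.

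Let $u\le t_m-2$. For each geodesic from $C_{u-1}$ to $0$, give its label to its last point on $C_u$. Two points $y,y'\in C_u$ with label $x$ cannot separate two points of $C_u$ with other labels. Indeed, the geodesics from $y$ and $y'$, up to their meeting point, form a crosscut of the disc which misses $0$. The geodesic from one of the other two points would hit this crosscut, and it would then have label $x$.

So the points with labels other than $x$ lie in a single component of the complement in $C_u$ of those with label $x$. When both kinds of points exist, call the two endpoints of this component the \emph{borders} of $x$ on $C_u$. Any closed arc which contains points of both kinds contains a border. On $\Good_m\cap\Flat_{u-1}$, the borders are determined by $\cG_{u-3}$.

\emph{Step 2. Collapsing blocks.} Let $\delta$ be small, with $2\pi/\delta\in\ZZ$. For $l\in\ZZ$, let $\varphi_l$ be the infimum of $\theta_T$ over the $T$-rays starting on $C_0$ at argument $l\delta$. Call the arc $[l\delta,(l+1)\delta]$ a \emph{jump} if $|\varphi_{l+1}-\varphi_l|>\delta^2/10$. Let $\Coll$ be the event that:
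\begin{itemize}
\item $\Flat_t$ holds for $0\le t\le T$;
\item for each $l$, all the $T$-rays from argument $l\delta$ have $\theta_T\le\varphi_l+\delta$;
\item there are at most $k-1$ jumps modulo $2\pi$.
\end{itemize}
By Theorem \ref{thm:flow}, \eqref{eq:regular} and Lemma \ref{lem:BM}(a), we have $\PP(\Coll^c)\le A_ke^{-\lambda_ks}+o(1)$.

Work modulo $2\pi$. Let $U$ be the union of the jumps, and let $V=\{\varphi_l:l\in\ZZ\}$. On $\Coll$, each of $U$ and $V$ is covered by $k-1$ arcs of length $2\delta$. Their laws are invariant under rotation by $\delta$. So for any fixed angle $\theta$,
\begin{equation}\label{eq:hit}
\PP\big(\Coll,\ \theta\text{ is within }3\delta\text{ of }U\cup V\big)\le Ck\delta .
\end{equation}
Let $\Coll_j,U_j,V_j$ be the corresponding objects for the core of block $j$. They are determined by the field in $\An(t_j+\ell,t_{j+1}-\ell)$.

\emph{Step 3. Rare events.} Call a family of events $(R_j)$ \emph{rare} if $\PP(\bigcap_{j\in I}R_j)\le q^{|I|}$ for all finite $I$, where $q$ can be made arbitrarily small by taking first $\delta$ and then $\gamma$ small. Shifts and finite unions of rare families are rare. By conditioning successively along the even or the odd indices, a family is rare if $R_j\in\cF_{t_{j+1}}$ and $\PP(R_j\mid\cF_{t_{j-1}})$ is uniformly small. The same holds if $R_j\in\cG_{t_j}$ and $\PP(R_j\mid\cG_{t_{j+1}})$ is uniformly small.

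Let $y_{i,j}$ be the value of $\theta_{t_j-3\ell}$ on a $(t_j-3\ell)$-ray from $a_i$, chosen in an $\cF_{t_j}$-measurable way. Fix $k$ indices in the enumeration of the labels. The following families, indexed by $0\le j\le m-2$, are rare.
\begin{enumerate}
\item[(R1)] $\Tame_{t_j}^c\cup\Tame_{t_{j+1}}^c\cup J_j^c\cup J_{j+1}^c$. This follows from Lemma \ref{lem:mix} and \eqref{eq:flat}; for $J_j^c$, first intersect with $\Tame_{t_{j-1}}$.
\item[(R2)] $\bigcup_i\Tie_{t_j-3\ell}(a_i)$, by Lemma \ref{lem:tie}.
\item[(R3)] $\Tame_{t_j}\cap\Coll_j\cap\{\text{some }y_{i,j}\text{ is within }\delta\text{ of }U_j\}$. Condition on $\cF_{t_j}$, and use Lemma \ref{lem:mix}(a) and \eqref{eq:hit}.
\item[(R4)] The event that $\Tame_{t_{j+1}}\cap\Coll_j\cap\Flat_{t_{j+1}+2}\cap\Good_m$ holds, and that one of the $k$ chosen labels has a border on $C_{t_{j+1}+3}$ with argument within $3\delta$ of $V_j$. Condition on $\cG_{t_{j+1}}$, which determines these borders, and argue as for (R3).
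\end{enumerate}

\emph{Step 4. Every collapsing block is charged to a rare event.} Suppose that $\Good_m$ holds, and that $P_1,\dots,P_k$ have distinct labels, which are the chosen ones. Suppose also that $\Coll_j$ holds, and that none of (R1), (R2), (R3) occurs at $j$.

Each $P_i$ enters the core of block $j$ within $o(1)$ of $y_{i,j}$, and so at distance more than $2\zeta$ from $U_j$. The complement of $U_j$ has at most $k-1$ components. So two geodesics $P_i,P_{i'}$ enter through the same component. Compare them with geodesics from the two ends of this component, using Lemma \ref{lem:ray}(d). Both leave the core within $2\delta$ of one and the same point of $V_j$. By $J_{j+1}$, their last points on $C_{t_{j+1}+3}$ have arguments within $3\delta$ of that point. These two last points have distinct labels, so the short arc between them contains a border of the label of $P_i$. Thus (R4) occurs at $j$.

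\emph{Step 5. Counting.} Let $R_j$ be the union of (R1)--(R4), with parameter $q$. On the event considered in Step 4, each $j\le m-2$ satisfies $R_j$ or $\Tame_{t_j}\cap\Coll_j^c$. The latter event lies in $\cF_{t_{j+1}}$ and has probability at most $2A_ke^{-\lambda_ks}$ given $\cF_{t_j}$. Either $R_j$ holds for a fraction at least $\beta$ of the indices, or the other event holds for a fraction at least $1-\beta$. Summing over the sets of indices and the choices of labels, the probability in the proposition is at most
\[
N^k2^m\Big(q^{\beta(m-1)}+(2A_k)^{m}e^{-(1-\beta)\lambda_ks(m-1)}\Big).
\]
Choosing $\delta$ so that $q^\beta\le e^{-\lambda_ks}$ for small $\gamma$ completes the proof.
\end{proof}

\subsection{From fixed points to all stars}

\begin{proposition}\label{prop:upper}
Fix $\beta'>0$. For small $\gamma$, almost surely,
\[
\dim_{\Euc}\fS_k\le2-(\lambda_k-\beta')(d_\gamma-2).
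\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:rational} and scaling, we may fix points $a_1,\dots,a_k$ and a compact set $K$ at distance at least $2$ from them. It suffices to consider the points $z\in K$ having arms $P_1,\dots,P_k$ which end at the $a_i$.

Fix $\beta$ small and $s$ large, and then $\gamma$ small. Let $n$ be large, and let $w$ be a point of the grid $r_n^{1+\beta}\ZZ^2$ nearest to $z$. Since $\xi(Q-2)\to1$, Proposition \ref{prop:est}(a) gives $2D_h(z,w)\le r_n^{1+3\beta/4}$ for all large $n$. In the rest of the proof, circles and events are centred at $w$. Let $\Gamma_i$ be the geodesic from $a_i$ to $w$. We show that one of four unlikely events occurs at $w$, none of which refers to $z$.

\emph{Case 1. $\Good_m$ fails for every $m\in[(1-\beta)n,n]$.} The family $(\Good_m^c)$ is rare, for the same reason as (R1). So this has probability at most $e^{-\lambda_ksn}$.

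\emph{Case 2. $\Lambda_{t_m}<r_n^{1+\beta/4}$ for some such $m$.} By a Gaussian tail bound, this has probability at most $r_n$.

Outside these cases, fix an $m$ in this range for which $\Good_m$ holds, and put $t=t_m$. Let $P_i^*\subseteq P_i$ be a crossing of $\An(t+1,t+2)$.

\emph{Case 3. Some $\Gamma_i$ is disjoint from $P_i^*$.} By Lemma \ref{lem:ray}(b), the part of $\Gamma_i$ between its first visits to $C_t$ and to $C_{t+3}$ lies in $A'$. The rest of $\Gamma_i$ is at distance at least $e^{-t}/20$ from $P_i^*$. So $\Sep_t$ gives a point of $P_i^*$ at distance at least $\rho e^{-t}$ from $\Gamma_i$. Let $B$ be a ball of radius $\rho e^{-t}/4$ centred within $\rho e^{-t}/8$ of that point. It can be taken from a deterministic family of $O(\rho^{-2})$ balls.

Then $\Gamma_i$ avoids $2B$, while $P_i$ has length at least $\rho'\Lambda_t$ in $B$. Moreover, $P_i$ followed by a geodesic from $z$ to $w$ has length at most
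\[
D_h(a_i,w)+2D_h(z,w)\le D_h(a_i,w)+r_n^{\beta/2}\Lambda_t .
\]
By Lemma \ref{lem:bump} and a union bound, such a pair of paths exists with probability at most $C_\gamma nr_n^{\beta/2}$.

\emph{Case 4. Each $\Gamma_i$ meets $P_i^*$.} By Proposition \ref{prop:geo}(b) at $a_i$, the paths $\Gamma_i$ and $P_i$ agree up to the meeting point. This includes the last visit of $\Gamma_i$ to $C_t$. So the last points of the $\Gamma_i$ on $C_t$ are distinct, and Proposition \ref{prop:arms} applies.

Since $L\to\infty$ as $\gamma\to0$, the four cases together have probability at most $C_\gamma n(A_k'e^{-(1-\beta)^2\lambda_ks})^n$. There are $O(e^{2(1+\beta)nL})$ relevant grid points. A first moment bound now shows that the dimension is at most
\[
2-\frac{(1-\beta)^2\lambda_ks-\log A_k'}{(1+\beta)L}.
\]
As $L\sim s/(d_\gamma-2)$, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

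Let $\gamma\in(0,2)$, and consider either notion of dimension. Since arms can be shortened, the dimension of $\fS_k\cap B_{e^{-t}}(0)$ is $\cG_t$-measurable. It is monotone in $t$, and by scaling its law does not depend on $t$. So it a.s.\ does not depend on $t$, and it equals the dimension of $\fS_k$. As $\bigcap_t\cG_t$ is trivial, it is a.s.\ constant.

The case $k=1$ of the asymptotics is immediate, since $\fS_1=\CC$. For $k\ge2$, the Euclidean formula follows from Propositions \ref{prop:lower} and \ref{prop:upper}. We convert it by a thick point argument, as in \cite{GP22}.

Let $\gamma$ be small and work in a bounded region. Use Proposition \ref{prop:est}(b) with moments of order $\pm\gamma^{-2}$, together with the Borel--Cantelli lemma. Almost surely, the following holds for every sufficiently small dyadic square, with side $r$ and centre $x$. The $D_h$-diameter of $B_{10r}(x)$ and the distance from $\partial B_r(x)$ to $\partial B_{2r}(x)$ are both within a factor $r^{-\gamma^{3/2}}$ of $r^{1-\omega}e^{\xi h_r(x)}$.

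Let $\mathcal T$ be the set of points lying in infinitely many dyadic squares for which $|h_r(x)|>\gamma^{2/5}\log r^{-1}$. Gaussian tail bounds give $\dim_{\Euc}\mathcal T\le2-\gamma^{4/5}/2$. Proposition \ref{prop:est}(a) then gives $\dim_{D_h}\mathcal T\le2-\gamma^{4/5}/3$. Since $\dim_{\Euc}\fS_k=2-O(\gamma)$, removing $\mathcal T$ does not change the Euclidean dimension of $\fS_k$.

For $z\notin\mathcal T$, every limit point of $\log D_h(z,w)/\log|z-w|$ as $w\to z$ is within $2\gamma^{7/5}$ of $1-\omega$. Decompose $\fS_k\setminus\mathcal T$ into countably many sets on which the resulting H\"older bounds are uniform. Using \eqref{eq:omega}, we obtain
\[
\dim_{D_h}(\fS_k\setminus\mathcal T)=\frac{\dim_{\Euc}\fS_k}{1-\omega}+O(\gamma^{7/5})=d_\gamma-(\lambda_k+o(1))(d_\gamma-2).
\]
This exceeds $\dim_{D_h}\mathcal T$, so it is also the dimension of $\fS_k$. \qed

\section{Open problems and conjectures}

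Let $k_{\max}(\gamma)$ be the largest $k$ for which $k$-stars exist. It is finite by \cite[Section 6.1]{BK25}, and it tends to infinity as $\gamma\to0$ by Theorem \ref{thm:main}. Our estimates are not uniform in $k$. Extrapolating them to the point where the dimension vanishes suggests the following.

\begin{conjecture}
As $\gamma\to0$, we have $k_{\max}(\gamma)\sim(48/(d_\gamma-2))^{1/3}$.
\end{conjecture}

It is asked in \cite[Section 6.2]{BK25} whether the geodesic between two fixed points can contain a $4$-star. Our results suggest that it can when $\gamma$ is small. A proof would need a version of Theorem \ref{thm:flow} centred at a typical point of that geodesic.

\begin{problem}
Fix $k$. For small $\gamma$, does the geodesic between two fixed points contain $k$-stars?
\end{problem}

\begin{problem}
Determine the set of $\gamma$ for which some two points are joined by four disjoint geodesics. By Theorem \ref{thm:four} it contains all small $\gamma$, and by \cite{MQ20} it does not contain $\sqrt{8/3}$.
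\end{problem}

\begin{thebibliography}{DFGPS20}
\small
\bibitem[Ald78]{Ald78} D.~Aldous. Stopping times and tightness. \emph{Ann. Probab.} 6 (1978).
\bibitem[Arr79]{Arr79} R.~Arratia. \emph{Coalescing Brownian motions on the line}. PhD thesis, University of Wisconsin, 1979.
\bibitem[BGH26]{BGH26} M.~Bhatia, E.~Gwynne and B.~Harper. Dimension lower bounds in random geometry via Lipschitz functions. arXiv:2606.10496.
\bibitem[BK25]{BK25} M.~Bhatia and K.~Kavvadias. Strong confluence of geodesics in Liouville quantum gravity. arXiv:2512.09219.
\bibitem[Dau23]{Dau23} D.~Dauvergne. The 27 geodesic networks in the directed landscape. arXiv:2302.07802.
\bibitem[DDDF20]{DDDF20} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132 (2020).
\bibitem[DFGPS20]{DFGPS20} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178 (2020).
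\bibitem[DG19]{DG19} J.~Ding and S.~Goswami. Upper bounds on Liouville first-passage percolation and Watabiki's prediction. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem[DG20]{DG20} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem[GM20]{GM20} E.~Gwynne and J.~Miller. Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$. \emph{Ann. Probab.} 48 (2020).
\bibitem[GM21]{GM21} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).
\bibitem[GP22]{GP22} E.~Gwynne and J.~Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.} 375 (2022).
\bibitem[GPS22]{GPS22} E.~Gwynne, J.~Pfeffer and S.~Sheffield. Geodesics and metric ball boundaries in Liouville quantum gravity. \emph{Probab. Theory Related Fields} 182 (2022).
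\bibitem[Gwy21]{Gwy21} E.~Gwynne. Geodesic networks in Liouville quantum gravity surfaces. \emph{Probab. Math. Phys.} 2 (2021).
\bibitem[HW96]{HW96} D.~Hobson and W.~Werner. Non-colliding Brownian motions on the circle. \emph{Bull. London Math. Soc.} 28 (1996).
\bibitem[Kav25]{Kav25} K.~Kavvadias. Preprint, 2025, Theorem 1.7, as cited in \cite[Section 6.1]{BK25}.
\bibitem[LG22]{LG22} J.-F.~Le Gall. Geodesic stars in random geometry. \emph{Ann. Probab.} 50 (2022).
\bibitem[Mie13]{Mie13} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210 (2013).
\bibitem[MQ18]{MQ18} J.~Miller and W.~Qian. The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem[MQ20]{MQ20} J.~Miller and W.~Qian. Geodesics in the Brownian map: strong confluence and geometric structure. arXiv:2008.02242.
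\bibitem[NT12]{NT12} J.~Norris and A.~Turner. Hastings--Levitov aggregation in the small-particle limit. \emph{Comm. Math. Phys.} 316 (2012).
\bibitem[Pis86]{Pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.
\end{thebibliography}
\end{document}
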